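\documentclass{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\thb}[1]{\vartheta\bigl(\overline{#1}\bigr)}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\msr}{msr}
\DeclareMathOperator{\col}{col}

\title{Orthonormal representations of graphs without complete bipartite subgraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many unit vectors fit in $\R^d$ if every $t$ of them include an orthogonal pair, and how long can their sum be? Balla, Letzter and Sudakov studied such questions through the maximum $\lambda(n,H)$ of $\thb{G}$ over $H$-free graphs $G$ on $n$ vertices, which they bounded in terms of the Tur\'an number when $H$ is a tree plus a vertex. We extend their bound to a wider class of graphs. This gives $\lambda(n,K_{3,s})=\Theta(n^{1/3})$ for fixed $s\ge3$, and $\lambda(n,K_{2,t})=\Theta(t+(tn)^{1/4})$ for all $2\le t\le n$. For large fixed $t$ we construct $K_{t,t}$-free graphs with orthonormal representations in dimension $n^{O(1/\sqrt t)}$. Hence $\lambda(n,K_{t,t})\ge n^{1-O(1/\sqrt t)}$, and there are $d^{\Omega(\sqrt t)}$ vectors as in the first question. This improves the bound $d^{\Omega(\log t/\log\log t)}$ of Alon and Szegedy.
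\end{abstract}

\section{Introduction}

An \emph{orthonormal representation} of a graph $G$ in $\R^d$ assigns a unit vector $f(v)$ to each vertex so that distinct non-adjacent vertices receive orthogonal vectors. The least possible $d$ is the \emph{minimum semidefinite rank} $\msr(G)$. The largest eigenvalue that the Gram matrix of such a representation can have is $\thb{G}$, the $\vartheta$-function of the complement of $G$, introduced by Lov\'asz \cite{L}. Equivalently,
\begin{equation}\label{eq:theta}
\thb{G}=\max \frac{\|\sum_v x_v\|^2}{\sum_v\|x_v\|^2},
\end{equation}
where the vectors $x_v$ are not all zero and $\ip{x_u}{x_v}=0$ for distinct non-adjacent $u,v$. By \eqref{eq:theta} and Cauchy--Schwarz, $\thb{G}$ is subadditive over partitions of the vertex set, and in particular $\thb{G}\le\chi(G)$. If $G$ has $n$ vertices, then each of these Gram matrices has trace $n$, so
\begin{equation}\label{eq:rank}
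\thb{G}\ge n/\msr(G).
\end{equation}

Following Balla, Letzter and Sudakov \cite{BLS}, let $\lambda(n,H)$ be the maximum of $\thb{G}$, and $\rho(n,H)$ the minimum of $\msr(G)$, over all $n$-vertex graphs $G$ with no subgraph isomorphic to $H$. Logarithms are to base $2$.

\subsection{Lov\'asz's problem and Tur\'an numbers}

Lov\'asz asked how long the sum of $n$ unit vectors can be when every three of them contain an orthogonal pair. The answer $\Theta(n^{2/3})$, due to Konyagin \cite{K} and Alon \cite{A}, corresponds to $\lambda(n,K_3)=\Theta(n^{1/3})$. For bipartite $H$, the function $\lambda(n,H)$ is related to the Tur\'an number $\ex(n,H)$. It was shown in \cite{BLS} that if $H$ is a connected graph on $h$ vertices, $H-v$ is a tree for some vertex $v$, and $\ex(n,H)\le cn^{1+\alpha}$ for all $n$, then $\lambda(n,H)\le 20\alpha^{-1}\sqrt{ch}\,n^{\alpha/2}$. Balla, Janzer and Sudakov \cite{BJS} noted that the proof also covers forests. Our first result removes the factor $\alpha^{-1}$ and, more importantly, allows $H-v$ to contain cycles.

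\begin{theorem}\label{thm:turan}
Let $H$ be a connected graph on $h\ge2$ vertices and let $v$ be a vertex of $H$.
\begin{enumerate}
\item If $H-v$ is a forest, then $\lambda(n,H)=O\bigl(1+\sqrt{h\ex(n,H)/n}\bigr)$, with an absolute implied constant.
\item Let $a\ge2$ be an integer. If $H-v$ has a bipartition with a side in which all but at most one of the vertices have degree at most $a$, then $\lambda(n,H)=O_{H,a}\bigl(1+(\ex(n,H)/n)^{1-1/a}\bigr)$.
\end{enumerate}
\end{theorem}

For $a=2$ the bound is again the square root of $\ex(n,H)/n$, and it now applies to $K_{3,s}$ and to the $3$-dimensional cube. For complete bipartite graphs, the upper bound in \cite{BLS} is $\lambda(n,K_{t,s})=O(n^{1-2/t+1/(t2^{t-1})})$. For $t=3$ this is $O(n^{5/12})$, while the lower bound proved there is $\Omega(n^{1/3})$. We improve the exponent for every $t\ge3$ and close the gap for $t=3$.

\begin{corollary}\label{cor:kts}
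For fixed $s\ge t\ge3$ we have $\lambda(n,K_{t,s})=O(n^{1-2/t})$. For fixed $s\ge3$ we have $\lambda(n,K_{3,s})=\Theta(n^{1/3})$.
\end{corollary}

Balla, Letzter and Sudakov also placed $\lambda(n,K_{2,t})$ between $\Omega(t^{1/4}n^{1/4})$ and $O(t^{3/4}n^{1/4})$, and asked for the true dependence on $t$. We answer this for the whole range of $t$, and find the leading constant when $t$ is fixed.

\begin{theorem}\label{thm:k2t}
For all $2\le t\le n$ we have $\lambda(n,K_{2,t})=\Theta\bigl(t+(tn)^{1/4}\bigr)$, with absolute implied constants. For fixed $t\ge2$ we have $\lambda(n,K_{2,t})=(1+o(1))\bigl((t-1)n\bigr)^{1/4}$.
\end{theorem}

When the forbidden graph is large and dense, $\lambda(n,H)$ is much bigger than $\sqrt n$. Feige \cite{Fe} proved that $\lambda(n,K_t)\ge n^{1-O(1/\log t)}$, and Balla \cite{B} proved that $\lambda(n,K_{t,t})\ge n^{1-O(\log\log t/\log t)}$. In the other direction, Alon and Kahale \cite{AK} showed that $\lambda(n,K_t)=O(n^{1-2/t})$. We replace the logarithms in both lower bounds by a power of $t$.

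\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that the following hold for all $n\ge2$.
\begin{enumerate}
\item If $2\le t\le\log n$, then $\lambda(n,K_{2t})\ge\lambda(n,K_{t,t})\ge n^{1-C/\sqrt t}$.
\item If $t\ge C\log^2n$, then $\lambda(n,K_{2t})\ge\lambda(n,K_{t,t})\ge n/(C\log^2n)$.
\end{enumerate}
\end{theorem}

By the second part, the ratio of $\vartheta$ to the independence number of an $n$-vertex graph can be $\Omega(n/\log^4n)$. Feige \cite{Fe} obtained the ratio $n/2^{O(\sqrt{\log n})}$. Feige, Langberg and Schechtman \cite{FLS} obtained $n/\log^{O(1)}n$ for the vector chromatic number, where inner products are only constrained by inequalities.

\subsection{Erd\H{o}s's problem on almost orthogonal vectors}

Erd\H{o}s asked for the largest number $\alpha(d,t)$ of unit vectors in $\R^d$ such that any $t+1$ of them include an orthogonal pair. Rosenfeld \cite{R} proved that $\alpha(d,2)=2d$. Alon and Szegedy \cite{AS} disproved a conjecture of F\"uredi and Stanley by showing that $\alpha(d,t)\ge d^{\Omega(\log t/\log\log t)}$. Balla \cite{B} strengthened this to $\rho(n,K_{t,t})\le n^{O(\log\log t/\log t)}$. On the other hand, $\alpha(d,t)=O(d^{(t+1)/3})$ for fixed $t\ge2$ by \cite{BLS}. Over fields of fixed positive characteristic, Haviv, Mattheus, Milojevi\'c and Wigderson \cite{HMMW} constructed such sets of size $d^{\Omega(t/\log t)}$, and asked for the much wider gap over $\R$ to be narrowed. As far as we know, the following is the first improvement of the Alon--Szegedy exponent over $\R$.

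\begin{theorem}\label{thm:rank}
There is an absolute constant $C$ such that the following hold for all $n\ge2$.
\begin{enumerate}
\item If $2\le t\le\log n$, then $\rho(n,K_{t,t})\le n^{C/\sqrt t}$.
\item If $t\ge C\log^2n$, then $\rho(n,K_{t,t})\le C\log^2n$.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:lower} follows from Theorem~\ref{thm:rank} and \eqref{eq:rank}. Moreover, a $K_{s,s}$-free graph with $s=\lfloor(t+1)/2\rfloor$ is $K_{t+1}$-free, so its representations use each vector at most $t$ times. Together with the trivial bound $\alpha(d,t)\ge d$ for small $t$, this gives the following.

\begin{corollary}
There is an absolute constant $c>0$ such that $\alpha(d,t)\ge d^{c\sqrt t}$ for every $t\ge1$ and all sufficiently large $d$.
\end{corollary}

Section~\ref{sec:rank} contains the proof of Theorem~\ref{thm:rank}. Section~\ref{sec:theta}, which is independent of it, contains the proofs of Theorem~\ref{thm:turan}, Corollary~\ref{cor:kts} and Theorem~\ref{thm:k2t}. We discuss the remaining gaps in Section~\ref{sec:end}.

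\section{Minimum semidefinite rank for $K_{t,t}$-free graphs}\label{sec:rank}

As in \cite{Fe,AS,B}, we sample vectors at random from a tensor power of a fixed set, an idea that goes back to Berman and Schnitger \cite{BS}. Those papers use only that large subsets of the fixed set contain an orthogonal pair. We find sets in which large subsets contain many orthogonal pairs.

\begin{definition}
A finite set $\Omega$ of unit vectors is \emph{$(p,R)$-robust} if, whenever $A,B\subseteq\Omega$ both have density at least $2^{-R}$, some vector of $A$ is orthogonal to at least $p|B|$ vectors of $B$.
\end{definition}

The counting argument in the next lemma is that of Alon and R\"odl \cite{AR}. It was applied to the finite field version of our problem in \cite{HMMW}.

\begin{lemma}\label{lem:product}
Let $\Omega\subseteq\R^D$ be $(p,R)$-robust, with $R\ge12$, and let $t\ge2R/p$. Then $\rho(n,K_{t,t})\le D^{\lceil 6\log n/R\rceil}$ for all $n\ge2$.
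\end{lemma}

\begin{proof}
Pick $x_1,\dots,x_t,y_1,\dots,y_t\in\Omega$ uniformly and independently. Let $B_i$ be the set of vectors of $\Omega$ orthogonal to none of $x_1,\dots,x_i$. Call step $i$ \emph{wasted} if $B_{i-1}$ has density at least $2^{-R}$ and $|B_i|>(1-p)|B_{i-1}|$. By robustness, given $x_1,\dots,x_{i-1}$, step $i$ is wasted with probability less than $2^{-R}$. If $B_t$ has density at least $2^{-R}$, then at most $R/p\le t/2$ steps are not wasted. This has probability at most $2^t2^{-Rt/2}$. Hence
\[
\Prob\bigl(\ip{x_i}{y_j}\ne0\text{ for all }i,j\bigr)\le 2^{t-Rt/2}+2^{-Rt}\le2^{-Rt/3}.
\]
Put $N=\lceil6\log n/R\rceil$. Give each of $n$ vertices the tensor product of $N$ independent uniform elements of $\Omega$, and join two vertices if their vectors are not orthogonal. Two vertices are adjacent exactly when they are non-orthogonal in all $N$ factors. The expected number of copies of $K_{t,t}$ is therefore less than $n^{2t}2^{-RtN/3}\le1$.
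\end{proof}

\subsection{Sign vectors}

Our first robust set has a short analysis, and gives the second part of Theorem~\ref{thm:rank}. We use Bonami's inequality (see \cite[Chapter 9]{OD}): if $f:\{\pm1\}^k\to\R$ and $0\le\tau\le1$, then $\sum_I\tau^{|I|}\hat f(I)^2\le\|f\|_{1+\tau}^2$. Related Fourier estimates for inner products appear in work of Rao and Yehudayoff \cite{RY}.

\begin{proposition}\label{prop:cube}
There is $0<\varepsilon<1/2$ such that, for every sufficiently large $k$ divisible by $4$, the set $\{x/\sqrt k: x\in\{\pm1\}^k,\ \prod_ix_i=1\}$ is $(1/\sqrt k,\varepsilon\sqrt k)$-robust.
\end{proposition}

\begin{proof}
Put $L=\varepsilon\sqrt k+1$. Let $A,B\subseteq\{x:\prod_ix_i=1\}$ have density at least $2^{-L}$ in $\{\pm1\}^k$. Pick $x\in A$ and $y\in B$ uniformly and independently, and put $a_I=\E\prod_{i\in I}x_i$ and $b_I=\E\prod_{i\in I}y_i$. Since $\ip xy$ is always divisible by $4$,
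\[
\Prob(\ip xy=0)=\frac2\pi\int_{-\pi/4}^{\pi/4}\E e^{i\theta\ip xy}\,d\theta=\frac2\pi\int_{-\pi/4}^{\pi/4}\cos^k\theta\sum_I(i\tan\theta)^{|I|}a_Ib_I\,d\theta .
\]
Apply Bonami's inequality to the indicator of $A$, scaled to have mean $1$, with $\tau=|\tan\theta|\le4|\theta|/\pi$. It gives $\sum_I\tau^{|I|}a_I^2\le2^{2L\tau}\le e^{2L|\theta|}$, and the same holds for $B$. By Cauchy--Schwarz, the terms with $I\ne\emptyset$ sum to at most $e^{2L|\theta|}-1$ in absolute value. Thus
\[
\sqrt k\,\Prob(\ip xy=0)\ge\frac{2\sqrt k}\pi\int_{-\pi/4}^{\pi/4}\cos^k\theta\,\bigl(2-e^{2L|\theta|}\bigr)\,d\theta\ \longrightarrow\ \frac2\pi\int_{-\infty}^\infty e^{-s^2/2}\bigl(2-e^{2\varepsilon|s|}\bigr)\,ds
\]
as $k\to\infty$, by dominated convergence. As $\varepsilon\to0$, the last expression tends to $\sqrt{8/\pi}>1$. So for small $\varepsilon$ and large $k$ we have $\Prob(\ip xy=0)\ge1/\sqrt k$, and the proposition follows by averaging over $x$.
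\end{proof}

\subsection{Quadratic forms}

With Lemma~\ref{lem:product}, sign vectors give the exponent $O(\log t/\sqrt t)$ for fixed $t$. To remove the logarithm we use a different set.

For a vector space $V$ over $\F_2$, let $\Q(V)$ be the space of polynomial functions $V\to\F_2$ that have degree at most $2$ and vanish at $0$. To $Q\in\Q(V)$ we associate the unit vector $\phi(Q)=|V|^{-1/2}\bigl((-1)^{Q(x)}\bigr)_{x\in V}$. These vectors are examples of stabilizer states. Note that $\phi(Q)$ and $\phi(Q')$ are orthogonal exactly when $Q+Q'$ is \emph{balanced}, that is, takes each value equally often.

\begin{proposition}\label{prop:quad}
Let $c=10^{-6}$. For all sufficiently large $\ell$, the set $\{\phi(Q):Q\in\Q(\F_2^\ell)\}$ is $(1/16,c\ell^2)$-robust.
\end{proposition}

Write $\partial_vQ(x)=Q(x+v)+Q(x)$. If $\partial_vQ\equiv1$ for some $v$, then $Q$ is balanced. A uniformly random form has about one such $v$ on average. We will show that, after restricting to suitable cosets, a sum $Q+Q'$ drawn from two large sets behaves in the same way.

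We first fix notation. Let $V=\F_2^m$. The characters of $\Q(V)$ are indexed by the symmetric $m\times m$ matrices $S$ over $\F_2$:
\[
\chi_S(Q)=(-1)^{\sum_{i\le j}q_{ij}S_{ij}}\qquad\text{for }Q(x)=\sum_{i\le j}q_{ij}x_ix_j .
\]
For non-empty $A\subseteq\Q(V)$, put $\hat A(S)=\E_{Q\in A}\chi_S(Q)$. For a subspace $U\le V$ with quotient map $\pi$, we identify $\Q(V/U)$ with the space of $U$-invariant forms. The matrices $xx^\top$ span all symmetric matrices, and $\chi_{xx^\top}(Q)=(-1)^{Q(x)}$. It follows that the annihilator of $\Q(V/U)$ is
\[
\Lambda_U=\{S:\pi S\pi^\top=0\}.
\]

We say that $A$ is \emph{$\kappa$-spread} if, for every $U$ of dimension at most $4$, the density of $A$ in each coset of $\Q(V/U)$ is at most $\kappa$ times its density in $\Q(V)$. In that case $\kappa\ge1$, and Parseval's identity gives
\begin{equation}\label{eq:spread}
\sum_{S\in\Lambda_U}\hat A(S)^2\le\kappa\qquad\text{whenever }\dim U\le4 .
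\end{equation}

A symmetric matrix $S$ of rank $r$ can be written as $XYX^\top$, where the columns of $X$ form a basis of the column space $\col S$, and $Y$ is an invertible symmetric $r\times r$ matrix. In particular, at most $2^{10}$ symmetric matrices have a given column space of dimension at most $4$. For a set $T$ of symmetric matrices of rank $r$, where $1\le r\le4$, define
\[
\Delta(T)=\max_{\dim U=r-1}|\{S\in T:U\subseteq\col S\}|\le2^{m+10}.
\]

The next three lemmas bound Fourier coefficients of low rank. They are in the spirit of the hypercontractive inequalities of Ellis, Kindler and Lifshitz \cite{EKL} for spaces of linear maps, but we prove what we need directly.

\begin{lemma}\label{lem:moment}
Let $h\ge1$ be an integer and let $B\subseteq\Q(V)$ have density at least $2^{-h^2}$. If $T$ is a set of symmetric matrices of rank $r$, where $1\le r\le4$, then
\[
\sum_{S\in T}|\hat B(S)|\le2^{30h}\,2^{m(r-1)/2}\,\Delta(T)^{1/2}.
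\]
\end{lemma}

\begin{proof}
We may assume that $T\neq\emptyset$. Choose signs so that $F=\sum_{S\in T}\pm\chi_S$ has mean $\sum_{S\in T}|\hat B(S)|$ on $B$. By H\"older's inequality this mean is at most $(2^{h^2}\E F^{2h})^{1/(2h)}$, where the expectation is over all of $\Q(V)$. Moreover, $\E F^{2h}$ is at most the number $N$ of solutions to $S_1+\dots+S_{2h}=0$ in $T$.

For such a solution write $S_i=X_iY_iX_i^\top$ as above. Then $XYX^\top=0$, where $X=(X_1|\cdots|X_{2h})$ and $Y$ is an invertible block diagonal matrix of order $2hr$. By Sylvester's rank inequality, $X$ has rank at most $hr$. So if $W_i=\col S_1+\dots+\col S_i$ and $a_i=\dim W_i-\dim W_{i-1}$, then $0\le a_i\le r$ and $\sum_i a_i\le hr$. In particular $|W_i|\le2^{4h}$.

Fix one of the at most $5^{2h}$ sequences $(a_i)$, and choose $S_1,S_2,\dots$ in turn. If $a_i=0$, there are at most $2^{16h+10}$ choices for $S_i$. If $a_i\ge1$, then $\col S_i$ contains an $(r-1)$-dimensional subspace spanned by $r-a_i$ vectors of $W_{i-1}$ and $a_i-1$ further vectors. Hence there are at most $2^{16h}2^{m(a_i-1)}\Delta(T)$ choices.

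Put $\sigma=\min\{1,\Delta(T)/2^m\}$, so that $\Delta(T)\le2^{m+10}\sigma$ and $2^m\sigma^{1/r}\ge1$. In both cases the number of choices is at most $2^{16h+10}(2^m\sigma^{1/r})^{a_i}$. Therefore $N\le(2^{16h+13})^{2h}(2^{mr}\sigma)^h$, and
\[
\sum_{S\in T}|\hat B(S)|\le2^{h/2+16h+13}\,2^{mr/2}\sigma^{1/2}\le2^{30h}\,2^{m(r-1)/2}\Delta(T)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:spectrum}
Let $A$ be $\kappa$-spread, let $1\le r\le4$ and let $\eta>0$. The set $T$ of symmetric matrices $S$ of rank $r$ with $|\hat A(S)|\ge\eta$ satisfies $\Delta(T)\le2^{12}\kappa\,\eta^{-2}\,2^{m/2}$.
\end{lemma}

\begin{proof}
Fix $U$ of dimension $r-1$, with quotient map $\pi$, and consider the matrices $S\in T$ with $U\subseteq\col S$. By \eqref{eq:spread}, at most $\kappa\eta^{-2}$ of them lie in $\Lambda_U$. Each of the others satisfies $\pi S\pi^\top=yy^\top$, where $y$ is the non-zero vector of $\pi(\col S)$. Since $y$ determines $\col S$, it arises from at most $2^{10}$ matrices. Let $y_1,\dots,y_L$ be the distinct vectors that arise, and pick one matrix $S_i$ for each $y_i$.

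For $i\ne j$ we have $\pi(S_i+S_j)\pi^\top=y_iy_i^\top+y_jy_j^\top$. This matrix has diagonal $y_i+y_j$ and column space $\{0,y_i,y_j,y_i+y_j\}$, so it determines $\{i,j\}$. It also vanishes modulo $y_i+y_j$. Hence the $\binom L2$ sums $S_i+S_j$ are distinct, and each lies in $\Lambda_{U'}$ for one of the at most $2^m$ subspaces $U'\supset U$ of dimension $r$. By \eqref{eq:spread}, $\sum_{i\ne j}\hat A(S_i+S_j)^2\le2^{m+1}\kappa$. With suitable signs, two applications of Cauchy--Schwarz give
\[
(\eta L)^2\le\E_{Q\in A}\Bigl(\sum_i\pm\chi_{S_i}(Q)\Bigr)^2\le L+\sum_{i\ne j}|\hat A(S_i+S_j)|\le L+L\sqrt{2^{m+1}\kappa}.
\]
Thus $L\le3\kappa\eta^{-2}2^{m/2}$. The number of matrices considered is at most $\kappa\eta^{-2}+2^{10}L$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:error}
Let $A$ be $\kappa$-spread and let $B$ have density at least $2^{-h^2}$, where $h\ge1$ is an integer. For $v,w\in V$, let $\delta(v,w)$ be the sum of $|\hat A(S)\hat B(S)|$ over all non-zero $S\in\Lambda_{\operatorname{span}(v,w)}$. Then
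\[
\E_{v,w\in V}\,\delta(v,w)\le2^{30h+17}\kappa^{1/2}\,2^{-m/8}.
\]
\end{lemma}

\begin{proof}
Let $U=\operatorname{span}(v,w)$, and suppose that $S=XYX^\top\in\Lambda_U$ has rank $r\ge1$. Then $(\pi X)Y(\pi X)^\top=0$, so $\pi X$ has rank at most $r/2$. This means that $\dim(U\cap\col S)\ge r/2$, and so $r\le4$. If $r\le2$, then one of $v,w,v+w$ lies in $\col S$. If $r\ge3$, then both $v$ and $w$ do. In either case a fixed $S$ of rank $r$ lies in $\Lambda_U$ with probability at most $2^82^{-mr/2}$.

Put $\eta=2^{-m/8}$, and split the matrices of rank $r$ according to whether $|\hat A(S)|<\eta$. Apply Lemma~\ref{lem:moment} to both classes, bounding $\Delta$ by $2^{m+10}$ for the first and by Lemma~\ref{lem:spectrum} for the second. We get
\[
\sum_{\operatorname{rank}S=r}|\hat A(S)\hat B(S)|\le2^{30h}2^{mr/2}\bigl(2^5\eta+2^6\kappa^{1/2}\eta^{-1}2^{-m/4}\bigr)\le2^{30h+7}\kappa^{1/2}\,2^{mr/2-m/8}.
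\]
Now multiply by $2^82^{-mr/2}$ and sum over $r=1,\dots,4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quad}]
Let $W=\F_2^\ell$ and let $A,B\subseteq\Q(W)$ have density at least $2^{-c\ell^2}$.

We first pass to a spread part of $A$. Choose a subspace $U\le W$ and a coset $Q_0+\Q(W/U)$ so as to maximise $2^{-\ell\dim U/40}$ times the density of $A$ in the coset. Put $u=\dim U$, $V=W/U$ and $m=\ell-u$. Comparing with the choice $U=0$ shows that $u\le40c\ell$. By maximality, the set $A'=\{Q\in\Q(V):Q_0+Q\in A\}$ is $2^{\ell/10}$-spread in $\Q(V)$.

At least half of $B$ lies in cosets of $\Q(V)$ in which $B$ has density at least $2^{-c\ell^2-1}$. Fix any such coset $Q_1+\Q(V)$. Put $B'=\{Q\in\Q(V):Q_1+Q\in B\}$ and $P=Q_0+Q_1$. Let $Z$ be the sum of independent uniform elements of $A'$ and $B'$. It suffices to prove that
\begin{equation}\label{eq:goal}
\Prob(P+Z\text{ is balanced})\ge1/8 .
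\end{equation}
Indeed, a uniform element of $Q_0+A'\subseteq A$ then has a balanced sum with at least $|B|/16$ elements of $B$ on average.

Define $\delta(\cdot,\cdot)$ as in Lemma~\ref{lem:error} for the sets $A'$ and $B'$, and let $\bar\delta$ be its mean. That lemma applies with $\kappa=2^{\ell/10}$ and some integer $h\le\ell/1000+2$. For large $\ell$ it gives
\begin{equation}\label{eq:small}
4^u\bar\delta\le2^{77+0.03\ell+0.05\ell-0.125\ell+17u/8}\le1/16 .
\end{equation}

Next we choose candidate directions. Let $\beta(x,y)=P(x+y)+P(x)+P(y)$. This is an alternating bilinear form, and $\partial_vP(x)=P(v)+\beta(v,x)$. Put
\[
U^\perp=\{v\in W:\beta(v,U)=0\},\qquad U_0=\{z\in U:\beta(z,W)=0\}.
\]
Then $U_0\le U^\perp$ and $\dim U^\perp=m+\dim U_0$. Let $W'$ be a complement of $U_0$ in $U^\perp$. As $|W'|=2^m$ and $u<m$, we can choose a set $I\subseteq W'\setminus U$ of size $2^{m-1}$. For $v\in I$, write $\bar v\neq 0$ for its image in $V$, and put
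\[
E_v=\{Q\in\Q(V):\partial_v(P+Q)\equiv1\}.
\]
If $Z\in E_v$ for some $v\in I$, then $P+Z$ is balanced.

The map $Q\mapsto\partial_{\bar v}Q$ sends $\Q(V)$ onto the $m$-dimensional space of $\bar v$-invariant affine functions on $V$, and its kernel is $\Q(V/\operatorname{span}(\bar v))$. The affine function $1+\partial_vP$ is invariant under translation by $v$, and by $U$ because $v\in U^\perp$. Hence $E_v$ is a coset of this kernel, of density $2^{-m}$.

Let $v,w\in I$ be distinct. If $\bar v=\bar w$, then $E_v\cap E_w=\emptyset$. Otherwise we would have $\partial_vP=\partial_wP$, and so $v+w\in U_0\cap W'=\{0\}$. If $\bar v\ne\bar w$, then $E_v\cap E_w$ is either empty or a coset of $\Q(V/\operatorname{span}(\bar v,\bar w))$, of density $2^{1-2m}$. Expanding the indicators of these cosets in characters, we obtain
\[
\Prob(Z\in E_v)\ge2^{-m}\bigl(1-\delta(\bar v,\bar v)\bigr),\qquad \Prob(Z\in E_v\cap E_w)\le2^{1-2m}\bigl(1+\delta(\bar v,\bar w)\bigr).
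\]
Each element of $V$ has at most $2^u$ preimages in $I$, and $\delta(x,x)\le\delta(x,y)$ for all $x,y\in V$. Therefore, by Bonferroni's inequality and \eqref{eq:small},
\[
\Prob\Bigl(Z\in\bigcup_{v\in I}E_v\Bigr)\ge\sum_{v\in I}\Prob(Z\in E_v)-\sum_{\{v,w\}\subseteq I}\Prob(Z\in E_v\cap E_w)\ge\frac12-2^u\bar\delta-\frac14-4^u\bar\delta\ge\frac18 .
\]
This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For the first part we may assume that $t$ is large, since $\rho(n,K_{t,t})\le n$. Put $\ell=\lfloor\sqrt t\rfloor$, so that $t\ge32c\ell^2$. Proposition~\ref{prop:quad} and Lemma~\ref{lem:product}, with $D=2^\ell$, give $\rho(n,K_{t,t})\le2^\ell n^{6/(c\ell)}$. Since $t\le\log n$, we have $2^\ell\le n^{1/\sqrt t}$, and the bound follows.

For the second part, choose $k=O(\log^2n)$ divisible by $4$, large enough for Proposition~\ref{prop:cube}, and with $\varepsilon\sqrt k\ge\max\{12,6\log n\}$. Then Lemma~\ref{lem:product} gives $\rho(n,K_{t,t})\le k$ for every $t\ge k$.
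\end{proof}

\section{Lov\'asz $\vartheta$-function for graphs with sparse neighbourhoods}\label{sec:theta}

The proof in \cite{BLS} colours each neighbourhood, which multiplies the bound by the square root of the number of colours. In the following lemma, the edges inside neighbourhoods cost an additive term instead. It can be seen as a dual form of the vector assignments used for MaxCut by Carlson et al.\ \cite{CKL} and by Glock, Janzer and Sudakov \cite{GJS}. MaxCut results of the same flavour for $K_{2,s}$ and $K_{3,s}$ are due to Alon, Krivelevich and Sudakov \cite{AKS}.

For vertex sets $Y$ and $Z$, not necessarily disjoint, let $e(Y,Z)$ be the number of adjacent pairs $(y,z)\in Y\times Z$.

\begin{lemma}\label{lem:key}
Let $G$ be $d$-degenerate and let $k,L\ge0$. Suppose that $e(Y,Z)\le k|Y|+L$ for every vertex $v$ and all $Y,Z\subseteq N(v)$ with $|Z|\le d$. Then
\[
\thb{G}\le1+4k+2\sqrt{d+L}.
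\]
\end{lemma}

\begin{proof}
Take vectors attaining \eqref{eq:theta}, with $\sum_v\|x_v\|^2=1$. Put $\Sigma=\sum_{uv\in E(G)}|\ip{x_u}{x_v}|$, so that $\thb{G}\le1+2\Sigma$. Order the vertices so that the set $Z_v$ of earlier neighbours of each vertex $v$ has size at most $d$, and put $c_{vw}=|Z_v\cap Z_w|$.

Let $y_u=\sum_{v:\,u\in Z_v}\pm x_v$, with signs chosen so that $\Sigma=\sum_u\ip{x_u}{y_u}$. By Cauchy--Schwarz,
\[
\Sigma^2\le\sum_u\|y_u\|^2\le d+\sum_v\sum_{w\in N(v)}c_{vw}|\ip{x_v}{x_w}|\le d+2k\Sigma+\sum_v\|x_v\|^2\sum_{w\in N(v)}(c_{vw}-k)_+ .
\]
In the last step we used $c_{vw}\le k+(c_{vw}-k)_+$, the inequality $2|\ip{x_v}{x_w}|\le\|x_v\|^2+\|x_w\|^2$, and the symmetry of $c_{vw}$.

Fix $v$ and let $Y=\{w\in N(v):c_{vw}>k\}$. Since $c_{vw}\le|N(w)\cap Z_v|$, the last inner sum is at most $e(Y,Z_v)-k|Y|\le L$. So $\Sigma^2\le d+L+2k\Sigma$, which gives $\Sigma\le2k+\sqrt{d+L}$.
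\end{proof}

To verify the hypothesis we need an unbalanced form of a theorem of F\"uredi \cite{F91}. We include the short proof.

\begin{lemma}\label{lem:furedi}
Let $F$ be a bipartite graph with a side in which all but at most one of the vertices have degree at most $a$. There is $C=C(F,a)$ such that any vertex sets $Y,Z$ in an $F$-free graph satisfy $e(Y,Z)\le C\bigl(|Y||Z|^{1-1/a}+|Z|\bigr)$.
\end{lemma}

\begin{proof}
By taking a random bipartition of the vertices, we may assume at the cost of a factor $4$ that $Y$ and $Z$ are disjoint. Put $h=\max\{a,|V(F)|\}$. Call an $a$-subset of $Y$ \emph{light} if it has fewer than $h$ common neighbours in $Z$.

For $z\in Z$, every $h$-subset of $N(z)\cap Y$ contains a light set. If not, we could map the exceptional vertex of $F$ (if there is one) to $z$, the opposite side of $F$ into this $h$-subset, and the remaining vertices greedily into $Z$. So if $d_z=|N(z)\cap Y|\ge h$, then $N(z)$ contains at least $\binom{d_z}a/\binom ha$ light sets. Each light set is counted for fewer than $h$ vertices $z$, and hence
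\[
\sum_{z:\,d_z\ge h}\binom{d_z}a\le h\binom ha\binom{|Y|}a .
\]
By H\"older's inequality, $\sum_{z:\,d_z\ge h}d_z=O_{h}(|Y||Z|^{1-1/a})$. The other vertices of $Z$ contribute at most $h|Z|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turan}]
Let $G$ be an $H$-free graph on $n$ vertices. Since $H$ is connected, $\lfloor n/j\rfloor\ex(j,H)\le\ex(n,H)$ for all $j\le n$. So $G$ is $d$-degenerate with $d=\lfloor4\ex(n,H)/n\rfloor$. Moreover, every neighbourhood in $G$ induces an $(H-v)$-free graph.

Suppose that $H-v$ is a forest. If $d<h$, then $\thb{G}\le\chi(G)\le d+1\le1+\sqrt{hd}$, so assume that $d\ge h$. A graph of minimum degree at least $h$ contains $H-v$, so subsets $Y,Z$ of a neighbourhood satisfy $e(Y,Z)\le2h(|Y|+|Z|)$. Lemma~\ref{lem:key}, with $k=2h$ and $L=2hd$, gives $\thb{G}=O(\sqrt{hd})$.

For the second part, Lemma~\ref{lem:furedi} lets us apply Lemma~\ref{lem:key} with $k=Cd^{1-1/a}$ and $L=Cd$. As $a\ge2$, this gives $\thb{G}=O_{H,a}(1+d^{1-1/a})$.
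\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kts}]
Deleting a vertex from $K_{t,s}$ leaves $K_{t-1,s}$, so Theorem~\ref{thm:turan} applies with $a=t-1$. We have $\ex(n,K_{t,s})=O(n^{2-1/t})$ by the K\H{o}v\'ari--S\'os--Tur\'an theorem, and $(1-\frac1t)(1-\frac1{t-1})=1-\frac2t$. The matching lower bound for $t=3$ follows from $\lambda(n,K_{3,3})=\Omega(n^{1/3})$, which is proved in \cite{BLS} using projective norm graphs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k2t}]
\emph{Upper bounds.} Let $G$ be $K_{2,t}$-free on $n$ vertices, so that any two vertices have at most $t-1$ common neighbours. Counting paths of length two gives
\begin{equation}\label{eq:cherries}
\sum_v\binom{d(v)}2\le(t-1)\binom n2,
\end{equation}
and the analogous inequality holds for every subgraph. Hence $G$ is $(1+\sqrt{tn})$-degenerate. Lemma~\ref{lem:key}, with $k=t-1$ and $L=0$, gives $\thb{G}=O(t+(tn)^{1/4})$.

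Now let $t$ be fixed. By \eqref{eq:cherries}, only $O(n^{4/5})$ vertices have degree above $n^{3/5}$. By subadditivity and the bound just proved, deleting them lowers $\thb{G}$ by $O(n^{1/5})$. So we may assume that $G$ has at most $n$ vertices and maximum degree at most $n^{3/5}$. Put $\gamma=((t-1)n+n^{3/5})^{1/2}$ and $b_u=1+d(u)/\gamma$. For each vertex $v$ we have $\sum_{u\in N(v)}d(u)\le d(v)+(t-1)n\le\gamma^2$, and therefore $\sum_{u\in N(v)}b_u\le\gamma b_v$.

Take a representation $f$ whose Gram matrix has largest eigenvalue $\thb{G}$. Let $M$ be the matrix with zero diagonal and off-diagonal entries $|\ip{f(u)}{f(v)}|$. Its largest eigenvalue $\mu$ is at least $\thb{G}-1$ and has a non-negative unit eigenvector $(a_v)$. With suitable signs, $\mu a_u=\ip{f(u)}{\sum_{v\in N(u)}\pm a_vf(v)}$, so
\[
\mu^2a_u^2\le\sum_{v\in N(u)}a_v^2+\sum_{v,w\in N(u)}M_{vw}a_va_w .
\]
Multiplying by $b_u$ and summing over $u$ yields
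\[
\mu^2\sum_ub_ua_u^2\le\gamma\sum_vb_va_v^2+t\mu\max_ub_u .
\]
As $\sum_ub_ua_u^2\ge1$, we get $\mu\le\sqrt\gamma+t\max_ub_u=((t-1)n)^{1/4}+O(n^{1/10})$.

\emph{Lower bounds.} Consider a $q$-regular graph, with loops allowed and counted once, whose vertices are partitioned into classes as follows: two distinct vertices have no common neighbour if they are in the same class, and exactly $r$ common neighbours otherwise. Its adjacency matrix satisfies $A^2=qI+r(J-J')$, where $J$ is the all-ones matrix and $J'$ is block diagonal with an all-ones block for each class. Since $J'$ is positive semidefinite, $\|Ax\|^2\le q\|x\|^2$ whenever $x$ is orthogonal to the all-ones vector. So $A+\sqrt q\,I$ is a Gram matrix. Deleting the loops leaves a $K_{2,r+1}$-free graph $G$, and by \eqref{eq:theta},
\[
\thb{G}\ge\frac{q+\sqrt q}{1+\sqrt q}=\sqrt q .
\]

For fixed $t$ we use F\"uredi's graph \cite{F96}, as in \cite{BLS}. Let $r=t-1$, let $q\equiv1\pmod r$ be prime, and let $\Gamma\le\F_q^*$ have order $r$. The vertices are the $(q^2-1)/r$ orbits of $\Gamma$ on $\F_q^2\setminus\{0\}$, and the orbits of $(x,y)$ and $(x',y')$ are adjacent if $xx'+yy'\in\Gamma$. The classes are given by the lines through the origin. By the prime number theorem in progressions we can take $q=(1-o(1))\sqrt{rn}$ with $q^2\le rn$. Adding isolated vertices gives the required bound.

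For general $t$ we use the additive version of this graph, and we may assume that $n\ge4$. Let $r$ be the largest power of $2$ below $t$, and let $q$ be the largest power of $2$ with $q^2\le rn$. Then $q\ge r\ge t/2$ and $q\ge\sqrt{rn}/2$. Take an additive subgroup $\Gamma\le\F_q$ of order $r$. On the $q^2/r\le n$ vertices of $\F_q\times(\F_q/\Gamma)$, join $(x,y)$ to $(x',y')$ if $y+y'=xx'+\Gamma$. This graph has the properties above, with the classes given by the first coordinate. Hence $\lambda(n,K_{2,t})=\Omega((tn)^{1/4})$. Finally, a copy of $K_t$ together with isolated vertices shows that $\lambda(n,K_{2,t})\ge t$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

We now know the order of $\lambda(n,K_{t,s})$ for fixed $s\ge t$ when $t\in\{2,3\}$, and in both cases it is $\sqrt{\ex(n,K_{t,s})/n}$. For $t=4$ and $s\ge7$, the lower bound of \cite{BLS} and Corollary~\ref{cor:kts} leave the exponent between $3/8$ and $1/2$.

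For large $t$ we have not determined the exponents. For $H\in\{K_t,K_{t,t}\}$ with $t\ge3$ fixed and $n$ large, our results together with those of \cite{AK,BLS} give
\[
n^{1-O(1/\sqrt t)}\le\lambda(n,H)\le n^{1-\Omega(1/t)}\qquad\text{and}\qquad n^{\Omega(1/t)}\le\rho(n,H)\le n^{O(1/\sqrt t)} .
\]
We were unable to decide whether $1/t$ is the correct order. There are at most $2^{\ell^2}$ quadratic forms on $\F_2^\ell$, so Lemma~\ref{lem:product} cannot give anything better than $1/\sqrt t$ from that set. On the other hand, $(p,R)$-robust sets in $\R^D$ with $p$ constant and $R=D^{\Omega(1)}$ for all large $D$ would give the exponent $O(\log t/t)$, matching what is known over finite fields. It would be interesting to know whether $R$ can be much larger than $\log^2D$ when $p$ is constant.

\end{document}
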